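\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\SL{\mathrm{SL}}
\def\X{\mathcal X}
\def\cS{\mathcal S}
\def\cL{\mathcal L}
\def\bb{\mathbf b}
\def\ve{\varepsilon}
\def\ep{\epsilon}
\parskip=\medskipamount

\begin{document}

\title{Quadratic irrationals with small partial quotients in Hooley's range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hooley counted the non-square $D\le x$ whose fundamental Pell solution is at most $D^{\frac12+\alpha}$. We show that for every $A\ge4$ and $\alpha<c_A$, almost all of the fields $\Q(\sqrt D)$ so obtained contain a periodic continued fraction with partial quotients at most $A$. Here $c_A$ is explicit, $c_4>\frac1{24}$, $c_5>\frac1{10}$, and $c_A$ tends to the endpoint $\frac12$ of Hooley's range.
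\end{abstract}
\maketitle

\section{Introduction}

McMullen \cite{Mc} asked whether every real quadratic field contains periodic continued fractions with partial quotients $1$ and $2$. The result below concerns small bounds on the partial quotients, for fields with a small unit.

Let $\ve_D$ be the fundamental solution of $t^2-Du^2=1$. Call $D$ \emph{$A$-good} if $\Q(\sqrt D)$ contains a purely periodic continued fraction with partial quotients at most $A$. Let $\delta=\delta_A$ be the Hausdorff dimension of the set of reals in $[0,1]$ with partial quotients at most $A$, and put
$$
c_A=\frac{4\delta-3}{10-8\delta}.
$$

\begin{theorem}\label{thm}
Let $A\ge4$ and $\alpha,\ep>0$. The number of non-square $D\le x$ with $\ve_D\le x^{\frac12+\alpha}$ that are not $A$-good is
\begin{equation}\label{exc}
O\big(x^{(\frac12+\alpha)(\frac52-2\delta)+\ep}\big).
\end{equation}
In particular, for $0<\alpha<c_A$,
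\begin{equation}\label{asym}
\big|\{D\le x \text{ non-square and $A$-good};\ \ve_D\le D^{\frac12+\alpha}\}\big|\sim\frac{4\alpha^2}{\pi^2}\,x^{\frac12}(\log x)^2 .
\end{equation}
\end{theorem}

One has $\delta_4>0.7889$, $\delta_5>0.8368$ and $\delta_{50}>\frac{307}{312}$ (see \cite{P-V}, \cite{B-K}). Also $1-\delta_A\le4/(A\log2)$ for $A>8$ by \cite{J}. Hence
$$
c_4>\tfrac1{24},\qquad c_5>\tfrac1{10},\qquad c_{50}>0.43,\qquad c_A>\tfrac12-\tfrac{24}A\quad(A>8).
$$
So \eqref{asym} holds for any given $\alpha<\frac12$ once $A\ge 24/(\frac12-\alpha)$.

\begin{remark}
Hooley \cite{H} proved \eqref{asym}, without the condition of being $A$-good, for every fixed $0<\alpha\le\frac12$. Bourgain \cite{B} showed that the condition can be imposed for $\alpha<\frac1{200}$ and an explicit $A\ge51$. He stressed the explicitness of the constants, and noted that his method does not cover Hooley's range.

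Later work on Zaremba's conjecture gives smaller alphabets. For $A=5$, Huang \cite{Hu} proved that the denominators have density one, and Magee, Oh and Winter \cite{M-O-W} obtained a power saving. Their exponent is unspecified, and so is the range of $\alpha$ it yields. For $A=4$, Kan \cite{K} obtained a positive proportion of the denominators.

The preprints of Shkredov \cite{Sh} and Zhang \cite{Z} announce Zaremba's conjecture with a large absolute bound. By Mercat's theorem \cite{M}, this makes every $D$ $A$-good for a sufficiently large $A$. It gives no information for small $A$, and we do not use it.
\end{remark}

\begin{remark}
Theorem \ref{thm} falls short of McMullen's conjecture. It treats only discriminants with a small unit, and it does not reach $A=2$ or $3$, where $\delta<\frac34$. Nor do we obtain the endpoint $\alpha=\frac12$ of \eqref{asym} for any fixed $A$.
\end{remark}

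As in \cite{B}, the Theorem is reduced to a problem on denominators. Let
$$
g_a=\begin{pmatrix}a&1\\1&0\end{pmatrix},\qquad v_0=\binom21,
$$
and let $\Gamma\subset \SL_2(\Z)$ be the free semigroup, with identity, generated by the $g_ag_{a'}$, $1\le a,a'\le A$. For $\gamma=g_{a_1}\cdots g_{a_n}\in\Gamma$, the integer $q(\gamma)=v_0\cdot\gamma v_0$ is the denominator of $[0;2,a_1,\dots,a_n,2]$. Set
$$
\mathcal R(n)=|\{\gamma\in\Gamma;\ q(\gamma)=n\}|.
$$

\begin{proposition}\label{prop}
Let $A\ge4$. There is $C_A>0$ such that, for every $\ep>0$,
$$
\mathcal R(n)=\Big(1+O\Big(\frac1{\log n}\Big)\Big)\,C_A\,\varphi(n)\,n^{2\delta-2}
$$
for all $n\le N$ outside a set of size $O(N^{\frac52-2\delta+\ep})$.
\end{proposition}

In particular, Zaremba's conjecture has $O(N^{0.83})$ exceptions up to $N$ with his bound $5$, and $O(N^{0.93})$ exceptions with the bound $4$.

To deduce the Theorem we use Mercat's construction \cite{M}. Let $\ve_D=t+u\sqrt D$ and suppose that $q(\gamma)=t$. Write
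$$
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad B=2e_1e_1^T+J,\qquad \tilde\gamma=g_2\gamma g_2,\qquad y=\tilde\gamma e_1 .
$$
Then $Bg_2=g_1^3$, $\tilde\gamma B\tilde\gamma^T=2yy^T+J$ and $e_1\cdot y=t$. So the matrix
$$
g_1^3\,\gamma\, g_2\,g_1^3\,\gamma^Tg_2=B\tilde\gamma B\tilde\gamma^T=(2e_1e_1^T+J)(2yy^T+J)
$$
has trace $4t^2-2$ and discriminant $(4tu)^2D$. Its fixed point
$$
[\overline{1,1,1,a_1,\dots,a_n,2,1,1,1,a_n,\dots,a_1,2}]
$$
therefore lies in $\Q(\sqrt D)$. Thus $D$ is $A$-good whenever $\mathcal R(t)>0$.

Since $D\mid t^2-1$, each $t$ arises from $O(t^\ep)$ values of $D$. The Proposition with $N=x^{\frac12+\alpha}$ now gives \eqref{exc}. For $\alpha<c_A$ and small $\ep$, the exponent in \eqref{exc} is less than $\frac12$, and \eqref{asym} follows from Hooley's theorem.

\begin{remark}
The Proposition is proved by the circle method, with words factored into blocks as in Bourgain and Kontorovich \cite{B-K}. On generic arcs, a bilinear estimate gives the exponent $\frac52-2\delta$. The work lies in obtaining the same bound on all the intermediate arcs, where the spectral gap of \cite{M-O-W} is too weak. Away from the centre of an arc we use local orthogonality (Lemma \ref{l3}). Near the centre we use Selberg's $\frac3{16}$ theorem (Lemmas \ref{l1}, \ref{l4} and \ref{l5}).

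Several devices are borrowed. Tensor squares are used as in \cite{C-H-H}, and large dimensions of representations as in \cite{S-X}. The weight in Lemma \ref{l4} is a height function in the sense of \cite{E-M}. For moduli without small prime factors, Lemma \ref{l2} is essentially in \cite{M-O-W}. We prove it for all moduli, with transfer operators refined as in \cite{B-D}.
\end{remark}

\section{Proof of the Proposition}

Fix a small $\ep>0$ and let $N$ be large. Implied constants may depend on $A$ and $\ep$, but those in exponents $O(\ep)$ are absolute. We write $e(y)=e^{2\pi iy}$, and $r\sim R$ for $R\le r<2R$. A sum $\sum_b^*$ runs over the reduced residues mod $r$.

Let $|\gamma|$ be the upper left entry of $\gamma\in\Gamma$. Then $|\gamma||\gamma'|\le|\gamma\gamma'|\le2|\gamma||\gamma'|$, and all entries of $\gamma\ne1$ are $\asymp|\gamma|$. The semigroup is closed under transposition. By Hensley \cite{He},
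\begin{equation}\label{count}
|\{\gamma\in\Gamma;\ |\gamma|\le Y\}|\ll Y^{2\delta}.
\end{equation}
The vectors $\gamma v_0$ are primitive and distinct, so for $|\gamma|\asymp Y$ their directions are $\gg Y^{-2}$ apart. The cone $\gamma\R_+^2$ has aperture $O(|\gamma|^{-2})$. Hence
\begin{equation}\label{cones}
\text{an angle of size $O(Y^{-2})$ meets $O(1)$ cones $\gamma\R_+^2$ with $|\gamma|\asymp Y$.}
\end{equation}

Let $\cS(Y)$ consist of the $\gamma$ with $|\gamma|\ge Y$ that have no proper prefix in $\Gamma$ with this property. Its elements have $|\gamma|\asymp Y$. Suppose that $X,Y\ge1$, $k=O(1)$ and $W=N/(XY^k)\ge N^\ep$. Then each $\gamma$ with $q(\gamma)\asymp N$ factors uniquely as
\begin{equation}\label{fact}
\gamma=\gamma_0\gamma_1\cdots\gamma_k\gamma',\qquad \gamma_0\in\cS(X),\quad \gamma_1,\dots,\gamma_k\in\cS(Y),\quad|\gamma'|\asymp W .
\end{equation}
We then put $v=\gamma_0^Tv_0$ and $w=\gamma'v_0$, so that $q(\gamma)=v\cdot\gamma_1\cdots\gamma_kw$. The $v$ are $O(X^{2\delta})$ distinct primitive vectors with both coordinates $\asymp X$. The same holds for the $w$, with $W$ in place of $X$.

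Let $\X_r$ be the set of primitive vectors in $(\Z/r\Z)^2$. The group $\SL_2(\Z)$ acts transitively on it, and $|\X_r|=r^2\prod_{p|r}(1-p^{-2})\asymp r^2$. For $\bb\in\X_r$, the lattice $\Lambda(\bb)=\Z\bb+r\Z^2$ has covolume $r$. Let $\lambda(\bb)$ be the length of its shortest nonzero vector. If $u\in\Z^2$ is primitive and $(b,r)=1$, then
\begin{equation}\label{lam}
\lambda(bu)\ge\min(|u|,r/|u|).
\end{equation}
Moreover, for $r\sim R$ and $\rho>0$,
\begin{equation}\label{near}
\Big|\Big\{(r',\bb');\ r'\sim R,\ \bb'\in\Z^2,\ \Big|\frac{\bb'}{r'}-\frac{\bb}r\Big|\le\rho\Big\}\Big|\ll1+\frac{R^2\rho}{\lambda(\bb)}+R^3\rho^2 .
\end{equation}
Indeed, $r\bb'-r'\bb$ is a vector of $\Lambda(\bb)$ of length at most $4R^2\rho$, and it determines $r'$ mod $r$.

Finally, fix a smooth $\psi\ge0$ supported in $[\frac12,3]$ and equal to $1$ on $[1,2]$. Put
$$
\Psi_\theta(y)=\psi(y/N)e(\theta y),\qquad S(\theta)=\sum_{\gamma\in\Gamma}\Psi_\theta(q(\gamma)),\qquad K_0=N^{\ep^2}.
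$$

We say that a representation of $\SL_2(\Z)$ has level $d$ if it factors through $\SL_2(\Z/d\Z)$ and through no smaller modulus.

\begin{lemma}\label{l1}
Let $\pi$ be an irreducible unitary representation of level $d\ge Y\ge1$. For coefficients $a_\gamma$ supported on the $\gamma\in\SL_2(\Z)$ with entries $O(Y)$,
$$
\Big\|\sum a_\gamma\pi(\gamma)\Big\|\ll Y^{3/4}\Big(\sum|a_\gamma|^2\Big)^{1/2}.
$$
\end{lemma}

\begin{proof}
Let $U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The conjugates of $U^{p^{j-1}}$ generate the kernel of reduction from $p^j$ to $p^{j-1}$. Since $\pi$ is a tensor product over the prime powers in $d$, the operator $\pi(U)$ has a primitive $d$-th root of unity $\zeta$ as an eigenvalue. Conjugation by diagonal matrices gives all the $\zeta^{a^2}$, $(a,d)=1$, as eigenvalues. Hence $\dim\pi\gg d^{1/2}$.

Fix a small hyperbolic disc $\mathcal D$ inside the standard fundamental domain. Let $\kappa(\gamma)$ be the measure of the set of $(z,z')\in\mathcal D^2$ with $\operatorname{dist}(z,\gamma z')\le T$. For a suitable $T=2\log Y+O(1)$, we have $\kappa\gg1$ on the support of $a$, and $\sum\kappa(\gamma)\ll Y^2$.

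Write $\pi\otimes\bar\pi=1\oplus\pi_0$. By Schur's lemma, $\pi_0$ is trivial on $-1$ and has no invariant vector. For a vector $x$ of $\pi_0$, put
$$
\Phi_x=\sum_{\gamma\in\mathrm{PSL}_2(\Z)}1_{\gamma\mathcal D}\,\pi_0(\gamma)x .
$$
The coordinates of $\Phi_x$ are functions of mean zero on the principal congruence surface of level $d$. On such functions the Laplacian is at least $\frac3{16}$, by Selberg \cite{Se}. The corresponding spherical functions are $O(e^{-\ell/4})$ at distance $\ell$. So integration over balls of radius $T$ is an operator of norm $O(e^{3T/4})$. Applying it to $\Phi_x$, pairing with $\Phi_y$ and unfolding, we get
$$
\sum_\gamma\kappa(\gamma)\langle\pi_0(\gamma)x,y\rangle\ll Y^{3/2}|x||y|.
$$
If $f$ is a unit vector, the invariant part of $f\otimes\bar f$ has norm $(\dim\pi)^{-1/2}$. Thus for unit vectors $f,g$,
$$
\sum_\gamma\kappa(\gamma)|\langle\pi(\gamma)f,g\rangle|^2\ll\frac{Y^2}{\dim\pi}+Y^{3/2}\ll Y^{3/2}.
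$$
The lemma follows by Cauchy--Schwarz.
\end{proof}

The next lemma will supply the main term.

\begin{lemma}\label{l2}
There are $C>0$ and $0<c<\frac12$, depending only on $A$, with the following property. Let $d\le N^c$ and $|\beta|\le N^{c-1}$, and let $h$ be a function on $\X_d$ with $|h|\le1$ and mean $\langle h\rangle$. Then
$$
\sum_{\gamma\in\Gamma}\Psi_\beta(q(\gamma))\,h(\gamma v_0)=\langle h\rangle\,\mathcal I(\beta)+O(N^{2\delta-c}),\qquad \mathcal I(\beta)=C\int\Psi_\beta(y)y^{2\delta-1}dy .
$$
\end{lemma}

\begin{proof}
Let $\pi$ be irreducible and unitary of some level, and let $s=\sigma+it$. For $x\in[0,1]$, define $j_\gamma(x)$ and $\gamma x\in[0,1]$ by $\gamma\binom1x=j_\gamma(x)\binom1{\gamma x}$. Then $j_\gamma\asymp|\gamma|$ and $(\gamma x)'=j_\gamma(x)^{-2}$. On $C^1$ functions from $[0,1]$ to the space of $\pi$, put
$$
M_\gamma f(x)=j_\gamma(x)^{-2s}\pi(\gamma)^{-1}f(\gamma x),\qquad \mathcal Z_s=\sum_{\gamma\in\Gamma}M_\gamma\quad(\sigma>\delta).
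$$
Since $M_\gamma M_{\gamma'}=M_{\gamma'\gamma}$, we have for $Y>1$
\begin{equation}\label{ren}
(1-\cL_Y)\mathcal Z_s=\sum_{|\gamma|<Y}M_\gamma,\qquad \cL_Y=\sum_{\gamma^T\in\cS(Y)}M_\gamma .
\end{equation}
We continue $\mathcal Z_s$ to $\delta-c_1\le\sigma\le2$, with $c_1>0$ independent of $\pi$. There are three cases.

(i) Suppose that $|t|\ge T_0$, a large constant. Take $Y^2\asymp|t|$ and use the norm $\|f\|_\infty+Y^{-2}\|f'\|_\infty$. If $f$ has norm $1$, then $M_\gamma f=(1+\tau_\gamma x)^{-2it}A_\gamma(x)$ with $A_\gamma,A_\gamma'\ll Y^{-2\sigma}$. Here the fractions $\tau_\gamma=\gamma_{12}/\gamma_{11}$ are distinct, hence $\gg Y^{-2}$ apart. Let $g=\cL_Yf$. Expand the square and integrate each off-diagonal term by parts, which gains a factor $(|t||\tau_\gamma-\tau_{\gamma'}|)^{-1}$. This gives
$$
\int_0^1|g|^2+Y^{-4}\int_0^1|g'|^2\ll Y^{2\delta-4\sigma}\log Y .
$$
For fixed $x$, an interval of length $Y^{-2}$ contains $O(1)$ of the points $\gamma x$, by \eqref{cones}. Sobolev's inequality on these intervals gives $\sum_\gamma|g(\gamma x)|^2\ll Y^{2+2\delta-4\sigma}\log Y$. Using Cauchy--Schwarz and the trivial bound $\|g'\|_\infty\ll Y^{2+2\delta-2\sigma}$, we find
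$$
\|\cL_Y^2\|\ll Y^{1+2\delta-4\sigma}\log Y .
$$
As $\delta>\frac12$, this is at most $\frac12$ for small $c_1$ and large $T_0$. So \eqref{ren} continues $\mathcal Z_s$ holomorphically, with a bound polynomial in $|t|$.

(ii) Suppose that $|t|\le T_0$ and that $\pi$ has level at least $Y$. Write $f(\gamma x)=f(0)+\int_0^11_{y<\gamma x}f'(y)dy$, and apply Lemma \ref{l1} and \eqref{count} for each $y$. This gives $\|\cL_Y\|_{C^1}\ll Y^{\delta+\frac34-2\sigma}$; the term of the derivative that contains $f'(\gamma x)$ is trivially $O(Y^{2\delta-2\sigma-2})$. As $\delta>\frac34$, the norm is at most $\frac12$ if $c_1$ is small and $Y$ is a large constant. Again \eqref{ren} applies.

(iii) There remain finitely many $\pi$, with $|t|\le T_0$. We have $\mathcal Z_s=(1-\cL)^{-1}$, where $\cL$ is the sum of the $M_\gamma$ over the generators of $\Gamma$. We use the standard theory of such operators (see \cite{P-P}). The essential spectral radius of $\cL$ is less than $1$ near $\sigma=\delta$, so $\mathcal Z_s$ is meromorphic there. For trivial $\pi$ and $s=\delta$, the Ruelle--Perron--Frobenius theorem gives a positive fixed function $h_0$, and a simple pole of $\mathcal Z_s$ whose residue is a positive operator.

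There is no other pole on $\sigma=\delta$. Indeed, suppose that $\cL f=f\ne0$, and let $\tilde f=f/h_0$. Then $\tilde f(x)$ is a convex combination, with positive weights, of the vectors $j_\gamma(x)^{-2it}\pi(\gamma)^{-1}\tilde f(\gamma x)$ over the words of any given length. At a maximum point $x_0$ of $|\tilde f|$, it follows that
$$
\tilde f(\gamma x_0)=j_\gamma(x_0)^{2it}\pi(\gamma)\tilde f(x_0)\qquad(\gamma\in\Gamma).
$$
So the closed set of maximum points is $\Gamma$-invariant, and it contains the attracting fixed point of each $\gamma\neq1$. At that point $j_\gamma$ is the larger eigenvalue of $\gamma$, and the identity shows that its $2it$-th power is a root of unity. The eigenvalues of $g_1^2$ and $g_2^2$ are multiplicatively independent, so $t=0$.

Now $\tilde f$ takes finitely many values on $\Gamma x_0$. By continuity, $\tilde f(\gamma_1\gamma x_0)=\tilde f(\gamma_1x_0)$ for a long word $\gamma_1$ and all $\gamma$. Hence $\tilde f(x_0)$ is fixed by $\pi(\Gamma)$. The group generated by $\Gamma$ contains $g_2g_1^{-1}=U$ and its transpose, so $\pi$ is trivial. After decreasing $c_1$, there are thus no further poles in case (iii).

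Apply $\mathcal Z_s$ to $(2+x)^{-2s}$ times a constant vector, and evaluate at $x=\frac12$. This shows that $\sum_\gamma q(\gamma)^{-2s}\pi(\gamma)^{-1}$ continues to $\sigma\ge\delta-c_1$. Its only pole is a simple one at $s=\delta$, for trivial $\pi$. Away from this pole it grows polynomially in $|t|$, uniformly in $\pi$. Now decompose $\ell^2(\X_d)$ into irreducibles, note that $\|h\|_2\le d$, and use Mellin inversion. The pole gives the main term, and the line $\sigma=\delta-c_1$ contributes $O\big(d(1+N|\beta|)^{O(1)}N^{2\delta-2c_1}\big)$.
\end{proof}

We turn to the $L^2$ bounds, beginning away from the centres of the arcs.

\begin{lemma}\label{l3}
If $R\ge1$, $K\ge K_0$ and $RK\le N^{1/2}$, then
$$
\sum_{r\sim R}\sideset{}{^*}\sum_b\int_{N|\beta|\sim K}\Big|S\Big(\frac br+\beta\Big)\Big|^2d\beta\ll N^{2\delta+\frac12+\ep}.
$$
\end{lemma}

\begin{proof}
By symmetry we may take $\beta>0$. Use \eqref{fact} with $X=(RK)^{1/2}$ and $Y=N^{\ep^3}$, and with $k$ the largest integer such that $Y^k\le N^{1/2}/RK$. Put $W_j=N/(XY^j)$ and $V=XY^k$. Then $W=W_k=N/V$ and $R\le V^2\le N/RK$. Define
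$$
F_k(\xi)=\sum_we(\xi\cdot w),\qquad F_{j-1}(\xi)=\sum_{\gamma\in\cS(Y)}F_j(\gamma^T\xi),\qquad S^*(\theta)=\sum_vF_0(\theta v).
$$
The frequencies of $F_j$ lie in $\R_+^2$ and have length $\asymp W_j$.

We have $S(\theta)=\int\hat\psi(\tau)S^*(\theta+\tau/N)d\tau$. The range $|\tau|>Y$ is negligible, and $Y^3=o(K)$. So it suffices to bound
$$
\Sigma=\sum_{r\sim R}\sideset{}{^*}\sum_b\int_{K/2\le N\beta\le3K}\Big|S^*\Big(\frac br+\beta\Big)\Big|^2d\beta .
$$
Let $\mathcal B_j$ be the set of pairs $(r,\bb)$ with $r\sim R$ and $\bb\in\X_r$ of the form $b(\gamma_1\cdots\gamma_j)^Tv$. For constants $B_j$ increasing quickly enough, put
$$
\Omega_j=\Big[\frac K{B_jW_j},\frac{B_jK}{W_j}\Big]^2,\qquad I_j=\sum_{(r,\bb)\in\mathcal B_j}\int_{\Omega_j}\Big|F_j\Big(\frac\bb r+\eta\Big)\Big|^2d\eta .
$$
Below we omit errors $O(N^{-100})$ coming from the tails of Schwartz functions.

First, $|S^*(\theta)|^2\ll X^{2\delta}\sum_v|F_0(\theta v)|^2$. Since $F_0$ has frequencies $O(W_0)$,
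$$
\Big|F_0\Big(\frac{bv}r+\beta v\Big)\Big|^2\ll W_0^2\int_{|\eta-\beta v|\le Y/W_0}\Big|F_0\Big(\frac{bv}r+\eta\Big)\Big|^2d\eta .
$$
Fix $r,\bb,\eta$. The vectors $v$ that contribute lie within an angle $O(Y/K)$ of $\eta$. If $bv\equiv b'v'\equiv\bb$ with $v\ne v'$, then $r\mid\det(v,v')\ne0$, so the angle between $v$ and $v'$ is $\gg R/X^2=1/K$. Thus $O(Y)$ pairs $(b,v)$ contribute, each for a set of $\beta$ of measure $O(Y/N)$. Consequently
\begin{equation}\label{first}
\Sigma\ll Y^2X^{2\delta}\frac N{RK}\,I_0 .
\end{equation}

Next we show that $I_{j-1}\ll I_j$. Let $\rho=Y^2/W_{j-1}$. The frequencies of $F_j\circ\gamma^T$ lie in $\gamma\R_+^2$ and have length $\asymp W_{j-1}$. By \eqref{cones}, their $\rho^{-1}$-neighbourhoods have bounded overlap as $\gamma$ runs over $\cS(Y)$.

Choose a Schwartz function $\phi$ with $|\phi|\ge1$ on the unit disc and $\hat\phi$ supported in the unit disc. Cover $\Omega_{j-1}$ by discs of radius $\rho$ with $\rho$-separated centres $z\in\Omega_{j-1}$. Apply Plancherel's theorem to $F_{j-1}(\bb/r+\eta)\phi((\eta-z)/\rho)$ and sum over $z$. We obtain
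$$
\int_{\Omega_{j-1}}\Big|F_{j-1}\Big(\frac\bb r+\eta\Big)\Big|^2d\eta\ll\sum_{\gamma\in\cS(Y)}\int_{\gamma^T\Omega'}\Big|F_j\Big(\frac{\gamma^T\bb}r+\eta\Big)\Big|^2d\eta,
$$
where $\Omega'$ is the $Y\rho$-neighbourhood of $\Omega_{j-1}$. Since $Y^3=o(K)$, we have $\gamma^T\Omega'\subset\Omega_j\cap\gamma^T\R_+^2$. These sets have bounded overlap by \eqref{cones}, and each $\gamma^T$ maps $\mathcal B_{j-1}$ injectively into $\mathcal B_j$. Hence $I_{j-1}\ll I_j$.

Finally, $\lambda(\bb)\gg R/V$ on $\mathcal B_k$, by \eqref{lam}. By \eqref{near}, the sets $\bb/r+\Omega_k$ cover $\T^2$ with multiplicity
$$
\ll1+\frac{RKV}W+\frac{R^3K^2}{W^2}=1+\frac{RKV^2}N+\frac{R^3K^2V^2}{N^2}\ll1 .
$$
So $I_k\ll W^{2\delta}$ by Parseval. Inserting this in \eqref{first}, and using $2\delta\ge1$ and the maximality of $k$, we get
$$
\Sigma\ll Y^2\frac{N^{1+2\delta}}{RK}Y^{-2\delta k}\le Y^3N^{2\delta+\frac12}.\qedhere
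$$
\end{proof}

Near the centres of the arcs, a main term has to be removed first. From now on,
$$
Y=N^\ep,\qquad M=Y^4,\qquad r\le 2N^{1/2}.
$$
For $d\mid r$, let $E_d$ be the operator on $\ell^2(\X_r)$ that averages over the fibres of $\X_r\to\X_d$. It commutes with $\SL_2(\Z)$, and it is the projection onto the vectors fixed by the principal congruence subgroup of level $d$. Since $E_dE_{d'}=E_{(d,d')}$, the operators
\begin{equation}\label{proj}
P^\flat=\sum_{d|r,\ d\le Y}\ \sum_{d'|d}\mu(d/d')E_{d'},\qquad P^\sharp=1-P^\flat
\end{equation}
are orthogonal projections. The range of $P^\sharp$ is the sum of the irreducible constituents of level greater than $Y$.

By \eqref{near}, the points $\bb/r$ can cluster where $\lambda(\bb)$ is small. To allow for this, put
$$
m(\bb)=\max\Big(1,\frac{\sqrt r}{M\lambda(\bb)}\Big),\qquad\|f\|_*^2=\sum_{\bb\in\X_r}\frac{|f(\bb)|^2}{m(\bb)}\le\|f\|_2^2 .
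$$

\begin{lemma}\label{l4}
We have $\|P^\sharp f\|_*\ll\|f\|_*$ for all $f$. If $f=P^\sharp f$ and $Tf(\bb)=\sum_{\gamma\in\cS(Y)}a_\gamma f(\gamma^T\bb)$ with $|a_\gamma|\le1$, then
$$
\|Tf\|_*^2\ll Y^{2\delta+\frac32}\|f\|_*^2 .
$$
\end{lemma}

\begin{proof}
Write $f=f_1+f_2$, with $f_1$ supported where $m=1$ and $f_2$ where $m>1$. A nonzero $n=(n_1,n_2)\in\Z^2$ lies in $\Lambda(\bb)$ for a proportion at most $\gcd(n_1,n_2)/r$ of the $\bb\in\X_r$. Hence
$$
\frac1{|\X_r|}\sum_{m(\bb)>1}m(\bb)\le\sum_{0<|n|\le\sqrt r/M}\frac{\gcd(n_1,n_2)}r\cdot\frac{\sqrt r}{M|n|}\ll\frac{\log N}{M^2}.
$$
For $d\le Y$, Cauchy--Schwarz then gives
$$
\|E_df_2\|_2^2\le\frac{|\X_d|}{|\X_r|}\|f_2\|_1^2\ll\frac{Y^2\log N}{M^2}\|f\|_*^2 .
$$
There are at most $Y^2$ terms in \eqref{proj}, so
\begin{equation}\label{flat}
\|P^\flat f_2\|_2^2\ll Y^{-2}(\log N)\|f\|_*^2 .
\end{equation}
Together with $\|P^\flat f_1\|_2\le\|f_1\|_2\le\|f\|_*$, this proves the first claim.

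If $f=P^\sharp f$, then $Tf=TP^\sharp f_1-TP^\flat f_2+Tf_2$. The first term satisfies the required bound by Lemma \ref{l1} and \eqref{count}. So does the second, by \eqref{flat} and the trivial estimate $\|T\|^2\ll Y^{4\delta}$.

For the third term, fix $\bb$ and let $n$ be a shortest vector of $\Lambda(\bb)$. Suppose that $m(\gamma^T\bb)>1$. A shortest vector of $\Lambda(\gamma^T\bb)=\gamma^T\Lambda(\bb)$ is then the image of a vector of length $O(Y\sqrt r/M)$, which is less than $\sqrt r$. This vector is primitive in $\Lambda(\bb)$, a lattice of covolume $r$, so it is $\pm n$. Therefore
$$
m(\gamma^T\bb)\le m(\bb)\,|n|/|\gamma^Tn| .
$$
Let $\omega_\gamma$ be the angle between $\gamma v_0$ and the line $n^\perp$. We have $|\gamma^Tn|\gg|n|/Y$, and also $|\gamma^Tn|\gg|n\cdot\gamma v_0|\gg Y\omega_\gamma|n|$. The directions $\gamma v_0$ are $\gg Y^{-2}$ apart, so
$$
\sum_{\gamma\in\cS(Y),\ m(\gamma^T\bb)>1}m(\gamma^T\bb)\ll m(\bb)\,Y\log Y .
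$$
By Cauchy--Schwarz,
$$
\frac{|Tf_2(\bb)|^2}{m(\bb)}\ll Y\log Y\sum_{\gamma\in\cS(Y)}\frac{|f(\gamma^T\bb)|^2}{m(\gamma^T\bb)} .
$$
Summing over $\bb$ gives $\|Tf_2\|_*^2\ll Y^{2\delta+1}(\log Y)\|f\|_*^2$.
\end{proof}

For $|\beta|\le K_0/N$, define a function on $\X_r$ by
$$
G(\bb)=\sum_{\gamma\in\Gamma}\Psi_\beta(q(\gamma))\,e\Big(\frac{\bb\cdot\gamma v_0}r\Big).
$$
Then $S(b/r+\beta)=G(bv_0)$. We split this as $S^\flat+S^\sharp$, where
$$
S^\flat(b,r,\beta)=(P^\flat G)(bv_0),\qquad S^\sharp(b,r,\beta)=(P^\sharp G)(bv_0).
$$

\begin{lemma}\label{l5}
For $1\le R\le N^{1/2}$ and $|\beta|\le K_0/N$,
$$
\sum_{r\sim R}\sideset{}{^*}\sum_b|S^\sharp(b,r,\beta)|^2\ll N^{2\delta+\frac32+O(\ep)}.
$$
\end{lemma}

\begin{proof}
Use \eqref{fact} with $X=R^{1/2}$, and with $k\ge0$ the largest integer for which $W\ge\max(R^{3/2},Y)$. Then $k\le1/\ep$ and $W\le Y^2R^{3/2}$.

The weight $\Psi_\beta(q(\gamma))$ is a smooth function of the $4k+4$ bounded entries of $v/X$, $\gamma_j/Y$ and $w/W$. Its derivatives of order $\ell$ are $O(K_0^\ell)$. After a fixed smooth cutoff, its Fourier transform has $L^1$ norm $O(K_0^{4k+5})=N^{O(\ep)}$. We may therefore replace the weight by a product of unimodular coefficients, one for each of $v,\gamma_1,\dots,\gamma_k,w$, all independent of $r$ and $b$. Since $P^\sharp$ commutes with the group action, $S^\sharp$ is replaced by
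$$
\sum_va_v\,(T_1\cdots T_kP^\sharp f_r)(bv),\qquad f_r(\bb)=F(\bb/r),\quad F(\xi)=\sum_wa_we(\xi\cdot w),
$$
where the $T_j$ are as in Lemma \ref{l4}.

Each $\bb$ equals $bv$ for $O(1)$ pairs $(b,v)$, because two such vectors $v$ make an angle $\gg R/X^2=1$. Also $m(bv)=1$ by \eqref{lam}. By Cauchy--Schwarz and Lemma \ref{l4}, the sum to be estimated is
$$
\ll N^{O(\ep)}X^{2\delta}Y^{k(2\delta+\frac32)}\sum_{r\sim R}\|f_r\|_*^2 .
$$
Partition $\T^2$ into squares $Q$ of side $\asymp1/W$. As $W\ge R^{3/2}$, \eqref{near} shows that the square containing $\bb/r$ contains $O(1+\sqrt R/\lambda(\bb))=O(Mm(\bb))$ of the points $\bb'/r'$. Since $F$ has frequencies $O(W)$, the large sieve gives
$$
\sum_{r\sim R}\|f_r\|_*^2\ll M\sum_Q\max_Q|F|^2\ll MW^2\int_{\T^2}|F|^2\ll MW^{2+2\delta}.
$$
Recalling that $XY^kW=N$, we arrive at the bound
$$
N^{2\delta+O(\ep)}(N/X)^{3/2}W^{1/2}\ll N^{2\delta+\frac32+O(\ep)}.\qedhere
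$$
\end{proof}

It remains to evaluate $S^\flat$. Let $r=dl$ with $d\le Y$, and let $y\in\Z^2$ be primitive. If a prime $p$ divides both $d$ and $l$, the fibres of $\X_r\to\X_d$ are invariant under translation by $(r/p)\Z^2$. Then $E_d$ annihilates the function $e(\bb\cdot y/r)$, and also $\mu(r)=0$. If $(d,l)=1$, then $E_d$ sends this function to
$$
\frac{\mu(l)}{|\X_l|}\,e\Big(\frac{\bar l\,\bb\cdot y}d\Big),\qquad l\bar l\equiv1\ (\mathrm{mod}\ d).
$$
The last exponential has mean $\mu(d)/|\X_d|$ over $y\in\X_d$. Assume $\ep<c/10$. In both cases Lemma \ref{l2} gives
$$
E_dG=\frac{\mu(r)}{|\X_r|}\mathcal I(\beta)+O(d^2r^{-2}N^{2\delta-c}).
$$
Since $P^\flat1=1$, it follows that
\begin{equation}\label{Sflat}
S^\flat(b,r,\beta)=\frac{\mu(r)}{|\X_r|}\mathcal I(\beta)+O(Y^4r^{-2}N^{2\delta-c}).
\end{equation}

Let $R_0=N^{1/2}/K_0$, and let $\mathfrak M$ be the union of the arcs $|\theta-b/r|\le K_0/N$ with $r\le R_0$ and $(b,r)=1$. These arcs are disjoint. For $N\le n\le2N$, write
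$$
\mathcal R(n)=\int_\T S(\theta)e(-n\theta)d\theta=\int_{\mathfrak M}S^\flat\,e(-n\theta)d\theta+\mathcal E(n).
$$
By Fourier inversion and the rapid decay of $\mathcal I$,
$$
\int_{|\beta|\le K_0/N}\mathcal I(\beta)e(-n\beta)d\beta=Cn^{2\delta-1}+O(N^{-10}).
$$
With $c_r(n)$ the Ramanujan sum, we also have
$$
\sum_{r\le R_0}\frac{\mu(r)c_r(n)}{|\X_r|}=\prod_p\Big(1-\frac{c_p(n)}{p^2-1}\Big)+O(N^{-1/3})=\zeta(2)\frac{\varphi(n)}n+O(N^{-1/3}).
$$
Put $C_A=\zeta(2)C$. Then \eqref{Sflat} yields
\begin{equation}\label{main}
\mathcal R(n)=C_A\varphi(n)n^{2\delta-2}+O(N^{2\delta-1-c/2})+\mathcal E(n).
\end{equation}

By Bessel's inequality and Lemma \ref{l5},
$$
\sum_n|\mathcal E(n)|^2\le\int_{\mathfrak M}|S^\sharp|^2+\int_{\T\setminus\mathfrak M}|S|^2\ll N^{2\delta+\frac12+O(\ep)}+\int_{\T\setminus\mathfrak M}|S|^2 .
$$
By Dirichlet's theorem, each $\theta\notin\mathfrak M$ has the form $b/r+\beta$ with $r\le N^{1/2}$ and $rN|\beta|\le N^{1/2}$. The $\theta$ with $N|\beta|>K_0$ are covered by $O(\log^2N)$ applications of Lemma \ref{l3}. The others have $r>R_0$. For these, Lemma \ref{l5} bounds the contribution of $S^\sharp$, and by \eqref{Sflat} that of $S^\flat$ is
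$$
\ll Y^8K_0N^{4\delta-1}R_0^{-2}\ll N^{2\delta+O(\ep)} .
$$
Altogether,
$$
\sum_{N\le n\le2N}|\mathcal E(n)|^2\ll N^{2\delta+\frac12+O(\ep)} .
$$
Hence $|\mathcal E(n)|\le N^{2\delta-1-\ep}$ for all but $O(N^{\frac52-2\delta+O(\ep)})$ of these $n$. Since $\varphi(n)\gg n/\log\log n$, the Proposition follows from \eqref{main} on summing over dyadic $N$ and renaming $\ep$. \qed

\end{document}
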